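\documentclass{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gs}{\mathfrak s}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{conj}{Conjecture}

\begin{document}

\title[Perfect powers, split towers and the Hodge index theorem]{Perfect powers in progressions, split towers and the Hodge index theorem}
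\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an irreducible binary form of degree at least two whose roots are real. We show that if $k$ is large in terms of $F$ alone, then for all coprime $n$ and $d\ge1$ and all $\ell\ge2$, one of the numbers $F(n+id,d)$, $0\le i<k$, has a prime factor greater than $k$ whose multiplicity is not divisible by $\ell$. We also extend the finiteness theorem of Bennett and Siksek to every totally real field. Both results rest on an analogue of the Schinzel--Tijdeman theorem for rational points. Its proof uses no Frey curves and no modularity theorem, and is not obstructed by trivial solutions.
\end{abstract}
\maketitle

\section{Introduction}

Erd\H{o}s and Selfridge \cite{ES} showed that no product of two or more consecutive positive integers is a perfect power. Erd\H{o}s conjectured that the same is true of long arithmetic progressions, in the sense that
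\begin{equation}\label{main}
n(n+d)\cdots(n+(k-1)d)=y^\ell,\qquad \gcd(n,d)=1,\quad \ell\ge2,
\end{equation}
has no solution in positive integers when $k$ is large. For large $k$, Bennett and Siksek \cite{BS} proved that a prime exponent in \eqref{main} is at most $\exp(10^k)$, so that each such $k$ admits finitely many solutions. Pratt \cite{Pr} excluded the exponents up to $(\log\log k)^{1/5}$, and Xu \cite{Xu} has very recently proved the conjecture, even with $O(k/\log k)$ factors omitted.

The hard part of the problem is the treatment of large exponents. For values of a polynomial at integers, these are excluded by the theorem of Schinzel and Tijdeman \cite{ST}. The corresponding statement for rational points follows from the $abc$-conjecture, and is open.

\begin{conj}
Let $F\in\Z[X,Y]$ be a form of degree at least three without repeated factors. If $F(n,d)=y^\ell$ with $\gcd(n,d)=1$ and $|y|>1$, then $\ell$ is bounded in terms of $F$.
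\end{conj}

The papers \cite{BS} and \cite{Xu} bound $\ell$ by means of Frey curves, as does the related work of Das and Pratt \cite{DP}. This approach is generally obstructed by \emph{trivial solutions}, which are present for every $\ell$ and survive level lowering. Xu overcomes the obstruction by locating three $\ell$-th powers in arithmetic progression and invoking a theorem of Darmon and Merel \cite{DM}, which is special to $\Q$.

In this paper we introduce a different method of bounding exponents. Our first application carries the problem of Erd\H{o}s from the linear form $X$ to forms of any degree.

\begin{thm}\label{thm:forms}
Let $F\in\Z[X,Y]$ be an irreducible form of degree at least two, all of whose roots are real. There is a constant $k_0$, depending only on $F$, with the following property. If $k\ge k_0$, $\ell\ge2$, $d\ge1$ and $\gcd(n,d)=1$, then more than $k/\sqrt{\log k}$ of the integers
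$$
F(n+id,\,d),\qquad 0\le i<k,
$$
have a prime factor $p>k$ whose multiplicity is not divisible by $\ell$. The same holds for $F=X$, provided that $\max(|n|,d)>k^2$.
\end{thm}

In particular, if $\alpha$ is an irrational, totally real algebraic integer and $k\ge k_0(\alpha)$, then $\prod_{0\le i<k}(n+(i+\alpha)d)$ is never a perfect power in $\Q(\alpha)$. For arbitrary progressions in a totally real field we obtain the theorem of Bennett and Siksek, with a much smaller bound for the exponent.

\begin{thm}\label{thm:fields}
Let $K$ be totally real, let $\epsilon>0$ and let $k\ge k_0(K,\epsilon)$. Let $S$ be the set of primes of $K$ above the rational primes $p\le k$. Consider the equation
$$
n(n+d)\cdots(n+(k-1)d)=by^\ell,\qquad dy\ne0,
$$
where $n,d,y\in\cO_K$, the elements $n$ and $d$ are coprime, $b$ is an $S$-unit and $\ell$ is prime. Then either $y$ is an $S$-unit or $\ell\le\exp(k^\epsilon)$. As $b$, $y$ and $\ell$ vary, only finitely many ratios $n/d$ occur.
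\end{thm}

The method is not confined to progressions. Write $h$ for the absolute logarithmic height, and $\gn(x)=\prod_\gp\gp^{\max(0,\ord_\gp x)}$ for the numerator of $x\in K^*$.

\begin{thm}\label{thm:ST}
For each totally real field $K$ there is a constant $C$ with the following property. Let $S$ be a nonempty finite set of primes of $K$. Let $b_0=0,b_1,\dots,b_m$ be elements of $\cO_K$ whose pairwise differences are $S$-units, where $m\ge C\cdot\#S$, and put
$$
\beta=1+h(1:b_1^{-1}:\cdots:b_m^{-1}).
$$
Let $\ell\ge e^{C\beta}$ be prime, and suppose that $x\in K\setminus\{b_0,\dots,b_m\}$ satisfies
\begin{equation}\label{H}
\ell\mid\ord_\gp\gn(x-b_i)\qquad\text{for all }\gp\notin S\text{ and }0\le i\le m.
\end{equation}
Then no prime outside $S$ divides any of the ideals $\gn(x-b_i)$.
\end{thm}

If the $b_i$ are rational integers, then $\beta=1+\log\lcm(b_1,\dots,b_m)$. Theorem \ref{thm:ST} proves the conjecture above for the forms $\prod(X-b_iY)$ whose degree is large compared with the number of primes dividing the discriminant. All of these forms have the trivial solution $F(1,0)=1$.

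The idea is as follows. Condition \eqref{H} allows us to lift $x$ to a rational point $P$ on many covers of the line, chosen so that every point above $0$ is also rational. Each prime dividing $\gn(x)$ brings $P$ close to one of the points above $0$. The Hodge index theorem forces these primes to be shared out very evenly. But they occur to the power $\ell$ or more, and so there are too few of them for this to be possible. To carry this out we need:
\begin{itemize}
\item the arithmetic Hodge index theorem of Faltings and Hriljac;
\item the Golod--Shafarevich inequality;
\item theorems of Soul\'e and Wiles on the Galois cohomology of Tate twists;
\item Alon's lower bound for the rank of a perturbed identity matrix;
\item for small exponents, the bound of Yu, Yuan and Zhou for the number of rational points on a curve.
\end{itemize}

Several steps have precedents. Metrics supported on discs were used by Bost \cite{Bo}, and our inequality is related to the methods of Runge and Mumford. Towers in which a rational point splits completely appear in \cite{FKV}, and Keller and Pagano \cite{KP} have applied Golod--Shafarevich arguments to arithmetic surfaces. The counting of generators by weight follows Hain and Matsumoto \cite{HM}, and the passage to a subgroup of finite index follows Ershov and Jaikin-Zapirain \cite{EJ}. Grouping the terms of a progression by a large common factor, and the curves of genus $2\ell-2$ in Section \ref{sec:proof}, occur in \cite{Xu}.

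Section \ref{sec:hodge} contains the basic inequality. The covers are constructed in Sections \ref{sec:galois} and \ref{sec:covers}, and give a weak bound for $h(x)$ in Section \ref{sec:height}. In Section \ref{sec:cyclic} we sharpen this bound and deduce Theorems \ref{thm:fields} and \ref{thm:ST}. Sections \ref{sec:sieve} and \ref{sec:proof} are devoted to Theorem \ref{thm:forms}.

\section{Covers with a Rational Fibre}\label{sec:hodge}

For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, and put $n_v=[L_v:\Q_v]/[L:\Q]$. Thus $h(x)=\sum n_v\log^+|x|_v^{-1}$ for $x\in L^*$. Let $\DD_v(a,r)$ be the open disc $|z-a|_v<r$ over $\C_v$, taken in the sense of Berkovich if $v$ is finite.

A \emph{cover} is a finite morphism $\pi:Y\to\PP^1$, where $Y$ is a smooth, projective, geometrically connected curve. It \emph{splits} over a disc if each component of the preimage of the disc maps isomorphically onto it. We call these components \emph{sheets}.

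\begin{lem}\label{lem:hodge}
Let $\pi$ be a cover of degree $N$ over $L$. Suppose that $\pi^{-1}(0)$ consists of $N$ points $Q_1,\dots,Q_N\in Y(L)$, and let $P\in Y(L)$ lie above $x\in L^*$. Let $r_v,\rho_v\in(0,1]\cap|\C_v|$ be equal to $1$ for almost all $v$, and suppose that $\pi$ splits over $\DD_v(0,r_v)$ and $\DD_v(x,\rho_v)$ for all $v$. Put
$$
E=1-\sum n_v\log r_v,\qquad E'=1-\sum n_v\log\rho_v,\qquad \lambda_v=\log^+(r_v/|x|_v).
$$
Let $\mu_j$ be the sum of $n_v\lambda_v$ over those $v$ for which $P$ lies on the sheet through $Q_j$ above $\DD_v(0,r_v)$, and let $\overline\mu$ be the mean of the $\mu_j$. Then
$$
\sum_j\mu_j\ge h(x)-E\qquad\text{and}\qquad \sum_j(\mu_j-\overline\mu)^2\ll E\,(E+E'+h(x)),
$$
with an absolute implied constant.
\end{lem}

\begin{proof}
The first inequality is clear. For the second, we begin by shrinking the discs. At each infinite place, replace $r_v$ by whichever of $r_v/2$ and $r_v/4$ is further from $|x|_v$. This changes the $\mu_j$ by at most $\log4$ in total. Then replace $\rho_v$ by $\min(\rho_v,r_v)$ at finite places, and by $\min(\rho_v,r_v)/5$ at infinite places. Now $\DD_v(x,\rho_v)$ does not meet the boundary of $\DD_v(0,r_v)$ for any $v$. With the new radii, put $e=-\sum n_v\log r_v$ and $e'=-\sum n_v\log\rho_v$. Then $0<e\ll E$ and $e'\ll E+E'$.

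Give $Q_j$ the Green function which equals $\log(r_v/|z|_v)$ on its sheet and vanishes elsewhere. Give $P$ the Green function which equals $\log(\rho_v/|z-x|_v)$ on its sheet above $\DD_v(x,\rho_v)$ and vanishes elsewhere. For almost all $v$ the sheets are residue discs of a smooth model, so we obtain adelic divisors $\overline Q_j$ and $\overline P$. The curvature $\nu_v$ of each is a probability measure on the boundary of its sheet.

For rational points $A\ne B$ the intersection number is given by
$$
\overline A\cdot\overline B=\sum_vn_v\Big(g_{A,v}(B)+\int g_{B,v}\,d\nu_{A,v}\Big);
$$
see \cite{CT}. For $A=B$ one replaces $g_{A,v}(B)$ by the value at $A$ of $g_{A,v}+\log|t|_v$, where $t\in L(Y)$ is a local parameter. All the integrals we need vanish, and we find that
$$
\overline Q_j^{\,2}=-e,\qquad \overline Q_i\cdot\overline Q_j=0\quad(i\ne j),\qquad \overline Q_j\cdot\overline P=\mu_j,\qquad \overline P^{\,2}=-e'.
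$$
The Hodge index theorem (see \cite{YZ} for the adelic form) asserts that a real combination of these divisors of degree zero has nonpositive square. Applied to $\overline P+\sum_j\big((\mu_j-\overline\mu)/e-1/N\big)\overline Q_j$, it gives
$$
\frac1e\sum_j(\mu_j-\overline\mu)^2\le e'+2\overline\mu+\frac eN.
$$
Since $\overline\mu\le h(x)$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:split}
Let $\pi$ be unramified outside $\{b_1,\dots,b_m\}$. Suppose that its geometric monodromy group has a normal series of length $a$ whose factors are elementary abelian $\ell$-groups. If $\DD_v(z_0,r)$ contains none of the $b_i$, then $\pi$ splits over $\DD_v(z_0,r\min(1,|\ell|_v)^{2a})$.
\end{lem}

\begin{proof}
At an infinite place the disc is simply connected. Let $v$ be finite. An \'etale $\Z/\ell\Z$-cover of a closed disc of radius $r'<r$ about $z_0$ is obtained by extracting the $\ell$-th root of a unit $u$, which we may normalize by $u(z_0)=1$. For $|z-z_0|_v\le r'|\ell|_v^2$ we have $|u-1|_v<|\ell|_v^2$, and so the binomial series for $u^{1/\ell}$ converges. Apply this to the $a$ layers of the Galois closure in turn, and let $r'$ tend to $r$.
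\end{proof}

If $0$ and $x$ are not among $b_1,\dots,b_m$, we may therefore apply Lemma \ref{lem:hodge} to such a cover with
\begin{equation}\label{E}
E=\beta+2a\log\ell,\qquad E'\le1+\sum_{i=1}^mh(x-b_i)+2a\log\ell\ll m(h(x)+\beta)+a\log\ell .
\end{equation}
Here we have used that $h(b_i)\le\beta$.

\section{The Galois Action on the Fundamental Group}\label{sec:galois}

In Sections \ref{sec:galois}--\ref{sec:cyclic}, the field $K$ is totally real, implied constants depend only on $K$, and $s=\#S\ge1$. In Sections \ref{sec:galois}--\ref{sec:height} we assume that the pairwise differences of $b_0=0,b_1,\dots,b_m\in\cO_K$ are $S$-units, that $\ell\ge5$ is a prime unramified in $K$, and that $x$ satisfies \eqref{H}.

Put $L=K(\zeta_\ell)$ and $\Delta=\Gal(L/K)\cong\F_\ell^*$, and write $G_K$ and $G_L$ for the absolute Galois groups. Let $\Gamma$ be the Galois group of the maximal extension of $K$ unramified outside $S$, $\ell$ and $\infty$.

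\begin{lem}\label{lem:coh}
We have $\dim H^1(\Gamma,\F_\ell(1))\ll s$. If $n\ge2$ is even, then $\dim H^1(\Gamma,\F_\ell(n))\ll s+n^2$.
\end{lem}

\begin{proof}
The first bound is Kummer theory. Let $n$ be even. As $K$ is totally real, Tate's Euler characteristic formula gives $\dim H^1\le1+\dim H^2$. By the localization sequence, and since the cohomological dimension is at most $2$,
$$
\dim H^2(\Gamma,\F_\ell(n))\le s+\dim H^2(\cO_K[1/\ell],\Z_\ell(n))/\ell .
$$
Let $w_n$ be the largest integer $w$ for which $\Gal(K(\zeta_w)/K)$ has exponent dividing $n$. Then $w_n\zeta_K(1-n)$ is a nonzero integer \cite{DR}. By a theorem of Wiles \cite[Theorem 1.6]{Wi}, its $\ell$-part is the order of $H^2(\cO_K[1/\ell],\Z_\ell(n))$. Now $w_n$ divides $(2^{cn}-1)(3^{cn}-1)$, where $c=[K:\Q]!$, and the functional equation gives $|\zeta_K(1-n)|\le\exp(O(n\log n))$. The second bound follows.
\end{proof}

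We know of no comparable bound for odd $n$. The construction in Section \ref{sec:covers} is designed to avoid needing one.

Let $\Pi$ be the geometric pro-$\ell$ fundamental group of $\PP^1\setminus\{b_1,\dots,b_m\}$, based at $0$. It is free of rank $m-1$, and its abelianization is $\Z_\ell(1)^{m-1}$. By Grothendieck's specialization theorem \cite[XIII]{SGA}, the group $G_K$ acts on $\Pi$ through $\Gamma$.

For a pro-$\ell$ group $G$, we write $D_n(G)$ for the Zassenhaus filtration. Thus $g\in D_n(G)$ if $g-1$ lies in the $n$-th power of the augmentation ideal of $\F_\ell[[G]]$. The group $D_2$ is the Frattini subgroup, and $D_n/D_{2n}$ is elementary abelian.

Let $R\subset\Pi$ be the closed normal subgroup generated by the $\ell$-th powers of the inertia generators at $b_1,\dots,b_m$, together with the elements $\sigma(g)g^{-1}$ for $\sigma\in G_L$ and $g\in\Pi$. It is stable under $G_K$.

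\begin{lem}\label{lem:R}
There is a constant $c_1=c_1(K)$ such that $R$ is normally generated by $m$ elements of $D_\ell(\Pi)$ together with, for each $n\ge1$, at most $m(c_1s)^n$ elements of $D_{n+1}(\Pi)$.
\end{lem}

\begin{proof}
It is enough to let $g$ run through a basis of $\Pi$, and $\sigma$ through topological generators of the image $\cG$ of $G_L$ in the automorphism group of $\Pi$. Let $\Pi_n\subset D_n(\Pi)$ be the lower central series, and let $\cG^n$ be the subgroup of $\cG$ acting trivially on $\Pi/\Pi_{n+1}$. The quotient $\cG/\cG^1$ is procyclic, and $\cG$ acts trivially on $\Pi/D_2(\Pi)$. For $n\ge1$ there is an equivariant injection
$$
\cG^n/\cG^{n+1}\hookrightarrow\Hom(\Pi/\Pi_2,\Pi_{n+1}/\Pi_{n+2}).
$$
The target is a sum of copies of $\Z_\ell(n)$, so $\cG^n/\cG^{n+1}\cong\Z_\ell(n)^{a_n}$ for some $a_n$. It remains to bound $a_n$.

Fix $M>n$, and let $\mathfrak g$ be the $\Q_\ell$-Lie algebra of the nilpotent group $\cG^1/\cG^M$. It is graded by the eigenspaces of any element of $G_K$ whose cyclotomic character has infinite order, and its piece of degree $n$ has dimension $a_n$. Since $\cG^1$ is the image of the absolute Galois group of $K(\zeta_{\ell^\infty})$, the abelianization of $\mathfrak g$ has the form $\bigoplus_j\Q_\ell(j)^{e_j}$. Inflation and restriction give $e_j\le\dim H^1(\Gamma,\Q_\ell(j))$. This dimension is $O(s)$ for $j=1$, and is at most $[K:\Q]$ for $j\ge2$ by a theorem of Soul\'e \cite{So}. Thus $\mathfrak g$ has $O(s)$ generators in each degree. Counting words of degree $n$ gives $a_n\le(O(s))^n$.
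\end{proof}

Put $G=\Pi/R$. Then $G_K$ acts on $G$ through $\Delta$, and $D_n(G)/D_{n+1}(G)$ is a sum of copies of $\F_\ell(n)$. The point $x$, together with a path from $0$ to $x$, defines a section $G_K\to\Pi\rtimes G_K$. Let $\varrho:G_K\to G\rtimes\Delta$ be the induced homomorphism, and put $H=\varrho(G_L)\subset G$.

\begin{lem}\label{lem:H}
The path may be chosen so that $H$ is stable under $\Delta$ and, for every $n$, the multiplicity of $\F_\ell(n)$ in $H/D_2(H)$ is at most $\dim H^1(\Gamma,\F_\ell(n))$.
\end{lem}

\begin{proof}
Let $\gp\notin S$ be prime to $\ell$. The points $0,b_1,\dots,b_m$ are distinct modulo $\gp$, so we may use the standard description of inertia in a specialization \cite[XIII]{SGA}, \cite{Be}. If $x$ meets none of $b_1,\dots,b_m$ modulo $\gp$, then inertia at $\gp$ has trivial image in $\Pi$. If $x$ meets $b_i$ with multiplicity $e$, then the image lies in the group generated by the $e$-th power of an inertia generator at $b_i$. This power belongs to $R$ by \eqref{H}. Hence $\varrho$ factors through $\Gamma$.

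By the Schur--Zassenhaus theorem, the image of $\varrho$ contains a conjugate of $\Delta$ under $G$. After changing the path, the image is $H\rtimes\Delta$. Then $H/D_2(H)$ is a $\Delta$-equivariant quotient of the kernel of $\Gamma\to\Delta$. As $\ell\nmid\#\Delta$, the bound follows by inflation and restriction.
\end{proof}

\section{Constructing Enough Covers}\label{sec:covers}

We use the Golod--Shafarevich theorem in the following form; see \cite{Er}.

\begin{thm}[Golod--Shafarevich]\label{thm:GS}
Let $W$ be the quotient of a free pro-$\ell$ group $\cF$ of rank $f$ by a family of relations $w_i\in D_{j_i}(\cF)$, and let $\mathcal I$ be the augmentation ideal of $\F_\ell[[W]]$. If $0<\tau<1$ and $1-f\tau+\sum\tau^{j_i}<0$, then $\sum_n\dim(\mathcal I^n/\mathcal I^{n+1})\tau^n$ diverges.
\end{thm}

In this situation $D_n(W)\ne D_{n+1}(W)$ for every $n$. Indeed, if equality held for some $n$, the Lie algebra generated by $W/D_2(W)$ would be nilpotent, and so of finite dimension. The algebra $\bigoplus\mathcal I^n/\mathcal I^{n+1}$ is a quotient of its enveloping algebra, and would have polynomial growth.

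\begin{prop}\label{prop:covers}
Suppose that $m/s$ is sufficiently large in terms of $K$. Then for every $n\ge1$ there is a cover over $L$, unramified outside $\{b_1,\dots,b_m\}$, such that
\begin{enumerate}
\item[(i)] its degree is at least $\ell^{\,m^2/9+n-1}$;
\item[(ii)] it satisfies the hypothesis of Lemma \ref{lem:split} with $a\ll\log2n$;
\item[(iii)] every point above $0$, and some point above $x$, is $L$-rational.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\widetilde H\subset\Pi$ be the preimage of $H$. We shall find subgroups of large index in $\Pi$ which contain $\widetilde H$.

Fix a complex conjugation $\iota\in G_K$. It preserves $\widetilde H$ and acts as $(-1)^j$ on $D_j(\Pi)/D_{j+1}(\Pi)$. Call an element $g$ \emph{even} if $\iota(g)=g$, and \emph{odd} if $\iota(g)=g^{-1}$. Since $\ell\ne2$, under an equivariant surjection of pro-$\ell$ groups even elements have even lifts and odd elements have odd lifts. (For the latter, lift the square root of the given element to some $g$ and take $g\,\iota(g)^{-1}$.)

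\medskip\noindent\textbf{Step 1.} By Lemmas \ref{lem:coh} and \ref{lem:H}, the image of $\widetilde H$ in $\Pi/D_2(\Pi)$ has dimension $O(s)$. Lift a basis of this image to odd elements of $\widetilde H$, and let $\Pi'$ be the quotient of $\Pi$ by their normal closure. Then $\Pi'$ is free of rank $m'\ge m/2$, the involution $\iota$ acts on it, and the image $H'$ of $\widetilde H$ lies in $U=D_2(\Pi')$.

\medskip\noindent\textbf{Step 2.} The graded restricted Lie algebra of $\Pi'$ is free. By Witt's theorem \cite{Wt}, its part of degree at least $2$ is free on homogeneous generators, of which $\binom{m'}2$ have degree $2$. Lift each generator of degree $j$ to an element of $D_j(\Pi')$ of the same parity as $j$. Give the free pro-$\ell$ group on these lifts the weighted Zassenhaus filtration, each lift having its degree as weight. The map from this group to $U$ is an isomorphism on graded Lie algebras, and hence a filtered isomorphism; compare \cite[\S3]{EJ}.

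Let $\cF$ be the free pro-$\ell$ group on the lifts of degree $2$, and let $\theta:U\to\cF$ kill all the other lifts. Then
$$
\theta\circ\iota=\theta\qquad\text{and}\qquad\theta(D_j(\Pi'))\subset D_{\lceil j/2\rceil}(\cF)\quad(j\ge2).
$$
In particular, $\theta$ kills every odd element of $U$.

\medskip\noindent\textbf{Step 3.} Let $W$ be the quotient of $\cF$ by the normal closure of $\theta(H')$. The group $\widetilde H$ is generated by $R$ and by lifts of bases of the $\F_\ell(j)$-eigenspaces of $H/D_2(H)$, for $1\le j\le\ell-1$. We list the resulting relations of $W$.

For odd $j$ we choose odd lifts, and these contribute nothing. For even $j$ there are $O(s+j^2)$ lifts. We may choose them in $D_j(\Pi)$, because the only eigenspaces occurring in $H/(H\cap D_j(G))$ are those of $\F_\ell(1),\dots,\F_\ell(j-1)$.

Next let $r\in D_j(\Pi')$ be the image of one of the normal generators of $R$, and let $y_1,\dots,y_{m'}$ be a basis of $\Pi'$. The normal closure of $r$ in $\Pi'$ is the normal closure in $U$ of the iterated commutators
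$$
[r,\underbrace{y_1,\dots,y_1}_{e_1},\dots,\underbrace{y_{m'},\dots,y_{m'}}_{e_{m'}}]\in D_{j+e_1+\cdots+e_{m'}}(\Pi'),\qquad0\le e_i<\ell .
$$
To see this, descend from $\Pi'$ to $U$ through subgroups of index $\ell$. At each stage, note that the conjugates of an element $r$ by $1,y,\dots,y^{\ell-1}$ generate the same group as the first $\ell$ of $r,[r,y],[r,y,y],\dots$.

Put $t=2/m'$, and give weight $t^j$ to each element that we have listed in $D_j(\Pi')$. By Lemma \ref{lem:R}, the total weight is at most
$$
(1-t)^{-m'}\Big(mt^\ell+m\sum_{j\ge1}(c_1s)^jt^{j+1}\Big)+O\Big(\sum_{j\ge2}(s+j^2)t^j\Big)\ll\frac sm .
$$
We may thus assume that it is at most $1/10$, and that $\binom{m'}2t^2\ge19/10$. Theorem \ref{thm:GS} applies to $W$ with $\tau=t^2$. Moreover, at most $t^{-2}/10$ of the relations lie outside $D_2(\cF)$, so that $\dim W/D_2(W)\ge\frac95t^{-2}\ge m^2/9$. It follows that
$$
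\#\big(W/D_{n+1}(W)\big)\ge\ell^{\,m^2/9+n-1}.
$$

\medskip\noindent\textbf{Step 4.} Let $V\subset\Pi$ be the preimage of the kernel of $U\to W/D_{n+1}(W)$. It contains $\widetilde H$ and $D_{2n+1}(\Pi)$. As $R\subset V$, the group $G_L$ preserves $V$ and acts trivially on $\Pi/V$. The subgroup $V\rtimes G_L$ therefore defines a cover over $L$, of degree $[\Pi:V]$, whose points above $0$ are all rational. As $\widetilde H\subset V$, the section defined by $x$ maps $G_L$ into $V\rtimes G_L$, which gives a rational point above $x$. Finally, the monodromy group is a quotient of $\Pi/D_{2n+1}(\Pi)$, and the series $D_1\supset D_2\supset D_4\supset\cdots$ proves (ii).
\end{proof}

\section{A First Bound for the Height}\label{sec:height}

\begin{prop}\label{prop:height}
Under the assumptions of Section \ref{sec:galois}, if $m/s$ is sufficiently large in terms of $K$, then
$$
h(x)\le\exp\big(O(s(\beta+\log\ell))\big).
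$$
\end{prop}

\begin{proof}
Discarding some of the $b_i$ does not increase $\beta$, so we may suppose that $m\ll s$. Write $h=h(x)$. Let $\omega$ be the number of primes outside $S$ dividing $\gn(x)$. By \eqref{H} with $i=0$,
\begin{equation}\label{few}
h\gg\ell\,\omega\log(\omega+2).
\end{equation}
There are at most $\Omega=\ell(\omega+s+[K:\Q])$ places of $L$ with $|x|_v<1$. Let $n\ge1$ be minimal such that $\ell^{\,m^2/9+n-1}\ge2\Omega$, and apply Lemma \ref{lem:hodge} to the cover of Proposition \ref{prop:covers}. By \eqref{E}, we have $E\ll\beta+\log2n\cdot\log\ell$.

Suppose that $h\ge2E$. At most $\Omega$ of the $\mu_j$ are nonzero, their sum is at least $h/2$, and $N\ge2\Omega$. By the Cauchy--Schwarz inequality,
$$
\frac{h^2}{8\Omega}\le\Big(\sum\mu_j\Big)^2\Big(\frac1\Omega-\frac1N\Big)\le\sum(\mu_j-\overline\mu)^2\ll Emh .
$$
Thus $h\ll\Omega mE$, and this is also true if $h<2E$. If $\omega\ge s+[K:\Q]$, comparison with \eqref{few} gives $\log\omega\ll mE$. In every case we conclude that $\log2\Omega\ll mE$, and hence that $h\le\exp(O(mE))$.

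It remains to show that $E\ll\beta+\log\ell$. This is clear if $n=1$. If $n\ge2$, then the minimality of $n$ gives
$$
(m^2+n)\log\ell\ll\log2\Omega\ll m\beta+m\log2n\cdot\log\ell .
$$
The ratio $m\log2n/(m^2+n)$ tends to $0$ as $m\to\infty$, uniformly in $n$. So for large $m$ the last term may be absorbed on the left. It is then $O(m\beta)$, and $E\ll\beta$.
\end{proof}

\section{A Closer Look at Cyclic Covers}\label{sec:cyclic}

So far we have used one large cover. We now use many small ones, together with the following result \cite[Theorem 9.3]{Al}.

\begin{thm}[Alon]\label{thm:Alon}
Let $M^{-1/2}\le\varepsilon<1/2$. A real $M\times M$ matrix whose diagonal entries are $1$, and whose other entries are at most $\varepsilon$ in absolute value, has rank $\gg\log M/(\varepsilon^2\log(1/\varepsilon))$. The implied constant is absolute.
\end{thm}

In the next proposition, the differences $b_i-b_j$ with $i,j\ge1$ need not be $S$-units. This will matter in Section \ref{sec:proof}.

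\begin{prop}\label{prop:gap}
There is a constant $C=C(K)$ with the following property. Let $b_0=0$, and let $b_1,\dots,b_m\in\cO_K$ be distinct $S$-units, where $m\ge Cs$. Let $\ell\ge e^{C\beta}$ be prime, and let $x$ satisfy \eqref{H}. Then
$$
h(x)\le\ell^{1/2}\qquad\text{or}\qquad h(x)\ge\ell^{m/2}.
$$
\end{prop}

\begin{proof}
Suppose that $\ell^{1/2}<h<\ell^{m/2}$, where $h=h(x)$. We shall choose an integer $J$ large in terms of $K$, and then $C$ large in terms of $J$. Implied constants will not depend on $J$. The $b_i$ are integers of height at most $\beta$, so both their number and their norms are at most $e^{O(\beta)}$. We may therefore assume that $\ell$ is unramified in $K$ and prime to every $b_i$, and that
$$
J\le m\le\ell^{1/4},\qquad \ell\ge2J,\qquad J\beta\le\log\ell .
$$

For $e\in\Z^m$ put $f_e(z)=\prod_{i=1}^m(1-z/b_i)^{e_i}$. We impose three conditions on $e$, each depending only on $e$ modulo $\ell$. The first is that
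\begin{equation}\label{moments}
\sum_ie_ib_i^{-j}\equiv0\pmod\ell\qquad\text{for }0\le j\le J.
\end{equation}
By \eqref{H} and the case $j=0$, we have $\ell\mid\ord_\gp f_e(x)$ for all $\gp\notin S$. Our second condition, that $f_e(x)=y_e^\ell$ for some $y_e\in K$, therefore amounts to $O(s)$ linear equations. The root $y_e$ is unique.

Put $r_v=\min(1,|b_1|_v,\dots,|b_m|_v)$ if $v\nmid\ell$, and $r_v=\ell^{-2/J}$ if $v\mid\ell$. We claim that the power series
$$
\phi_e(z)=f_e(z)^{1/\ell}=\exp\Big(-\sum_{j\ge1}\frac{z^j}{j\ell}\sum_ie_ib_i^{-j}\Big)\in K[[z]]
$$
converges on $\DD_v(0,r_v)$. For $v\nmid\ell$ this follows from the binomial theorem. Let $v\mid\ell$. The terms of the exponent with $j\le J$ have absolute value less than $\ell^{-2/J}$, by \eqref{moments}. Those with $j>J$ have absolute value at most $\ell^{\,1+\ord_\ell j-2j/J}\le\ell^{-1}$. Both bounds are smaller than $\ell^{-1/(\ell-1)}$, which proves the claim.

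For each place $v$ of $K$ with $|x|_v<r_v$, the formula $\chi_v(e)=y_e/\phi_e(x)$ defines a homomorphism to the $\ell$-th roots of unity in $K_v$, trivial on $\ell\Z^m$. Our third condition is that $\chi_v(e)=1$ for all such $v$ in $S$. The three conditions define a subspace $\cC\subset\F_\ell^m$ of codimension $O(J+s)$. Hence $\#\cC\ge\ell^{m/2}$.

If $\chi_v$ is nontrivial on $\cC$, then $\zeta_\ell\in K_v$. So $v$ is a prime outside $S$ which divides $\gn(x)$ and has norm greater than $\ell$. If there are $\omega$ such primes, then $h\gg\ell\omega\log(\ell+\omega)$ by \eqref{H}. On distinguishing the cases $\ell\omega\le\sqrt h$ and $\ell\omega>\sqrt h$, we obtain
\begin{equation}\label{rank}
1+\ell\omega\ll h/\log h .
\end{equation}

Let $e\in\cC$ be nonzero. We apply Lemma \ref{lem:hodge}, over $K(\zeta_\ell)$, to the cover $y^\ell=f_e(z)$ and the point $P=(x,y_e)$. The sheets above $\DD_v(0,r_v)$ are given by $y=\zeta\phi_e(z)$ with $\zeta^\ell=1$. Thus
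$$
E=\beta+2J^{-1}\log\ell\le3J^{-1}\log\ell,
$$
while $E'\ll mh$ by \eqref{E}. Put $\Lambda=\sum n_v\lambda_v\ge h/2$, the sum being over the places of $K$. The number $\mu_j$ belonging to the point $(0,1)$ is $\mu(e)=\sum_{\chi_v(e)=1}n_v\lambda_v$. The lemma gives
$$
\big(\mu(e)-\Lambda/\ell\big)^2\ll J^{-1}mh\log\ell .
$$

Regard the $\chi_v$ as complex characters of $\cC$, and define
$$
\psi(e)=\frac{\ell\mu(e)-\Lambda}{(\ell-1)\Lambda}=\frac1{(\ell-1)\Lambda}\sum_vn_v\lambda_v\sum_{j=1}^{\ell-1}\chi_v(e)^j .
$$
Then $\psi(0)=1$, and $|\psi(e)|\le\varepsilon$ for $e\ne0$, where $\varepsilon^2=c_2m\log\ell/(Jh)$ for a constant $c_2\ge1$. Our assumptions ensure that $1/\#\cC\le1/h\le\varepsilon^2<1/4$. Since $\psi$ is a combination of at most $1+\ell\omega$ characters, the real matrix $(\psi(e-e'))_{e,e'\in\cC}$ has rank at most $1+\ell\omega$. By Theorem \ref{thm:Alon},
$$
1+\ell\omega\gg\frac{m\log\ell}{\varepsilon^2\log h}\gg\frac{Jh}{\log h}.
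$$
For large $J$ this contradicts \eqref{rank}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ST}]
If $C$ is large, Proposition \ref{prop:height} gives $h(x)\le\ell^{O(s)}<\ell^{m/2}$. Proposition \ref{prop:gap} then shows that $h(x)\le\ell^{1/2}$, and so $h(x-b_i)\ll\ell^{1/2}$ for all $i$. A prime outside $S$ dividing $\gn(x-b_i)$ would force $h(x-b_i)\gg\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Put $x=n/d$, so that $\gn(x+i)=(n+id)$. A prime outside $S$ divides at most one term, and does so to a multiplicity divisible by $\ell$. Let $-b_1,\dots,-b_m$ be the positive integers below $k$ with no prime factor greater than $k^{\epsilon/2}$. Then $m\gg_\epsilon k$, while $s\ll k/\log k$ and $\beta\ll k^{\epsilon/2}\log k$. The first assertion follows from Theorem \ref{thm:ST}.

For every solution there is thus a prime $\ell'\le\exp(k^\epsilon)$ dividing $\ord_\gp(n+id)$ for all $i$ and all $\gp\notin S$; if $y$ is an $S$-unit we take $\ell'=2$. Hence $x$ is the $z$-coordinate of a $K$-rational point on one of finitely many curves
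$$
ay^{\ell'}=\frac{z(z+1)(z+2)}{(z+3)(z+4)(z+5)} .
$$
These have genus $2\ell'-2\ge2$, and Faltings' theorem completes the proof.
\end{proof}

\section{Short Progressions Inside a Long One}\label{sec:sieve}

We turn to Theorem \ref{thm:forms}. From now on, implied constants may depend on $F$, and $k$ is large. Let $F(-\alpha,1)=0$, and put $K=\Q(\alpha)$ and $x=n/d+\alpha$. The hypotheses of the theorem imply that
\begin{equation}\label{big}
x\text{ is not a rational number with }h(x)\le2\log k .
\end{equation}
In particular $x+i\ne0$ for $0\le i<k$.

Let $p$ be a prime which is large in terms of $F$. Then at most one prime $\gp$ above $p$ divides a given $\gn(x+i)$. It has norm $p$, and its multiplicity is $\ord_pF(n+id,d)$. Conversely, let $\gp$ have norm $p$. If $p\mid d$, then $\gp$ divides no $\gn(x+i)$. Otherwise $\gp^e$ divides $\gn(x+i)$ for $i$ in exactly one class modulo $p^e$. We shall use Mertens' estimates for the primes of degree one in $K$ without comment.

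For each $\gp$ above a prime $p\le k$, choose an index $i_\gp\in[0,k)$ at which $\ord_\gp\gn(x+i)$ is maximal. Following Erd\H{o}s, let $I_0$ be the set of the remaining indices, so that $\#I_0=k-O(k/\log k)$. Then
\begin{equation}\label{erdos}
\ord_\gp\gn(x+i)\le\ord_\gp(i-i_\gp)\qquad(i\in I_0).
\end{equation}
Let $\gq_i(Z)$ be the part of $\gn(x+i)$ above the primes $Z<p\le k$, and let $q_i(Z)$ be its norm.

\begin{lem}\label{lem:sieve}
There is an absolute constant $A$ with the following property. Suppose that $\exp((\log k)^{2/3})\le Z\le k^{1/(200A)}$, and put $\lambda=\log Z/\log k$. Then for some $Z'\in[Z,Z^A]$, at least $\lambda k$ indices satisfy $q_i(Z')\le k/Z'^{24}$.
\end{lem}

\begin{proof}
Put $X_i=\log(k/q_i(Z))\le\log k$. Let $\xi$ be the sum of $(\log p)/p$ over the primes of $K$ which divide $d$ and have prime norm $p\in(Z,k]$. By \eqref{erdos},
$$
\sum_{i\in I_0}\log q_i(Z)\le k\big(\log(k/Z)-\xi+O(1)\big),\qquad\text{and so}\qquad\sum_{i\in I_0}X_i\ge k\xi .
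$$
If $X_i\ge24\log Z$ for at least $\lambda k$ indices, we take $Z'=Z$. Otherwise the positive $X_i$ have sum at most $25k\log Z$, and therefore
\begin{equation}\label{tails}
\xi\le25\log Z,\qquad\sum_{i\in I_0}\max(0,-X_i)\le25k\log Z .
\end{equation}

Take $Z'=Z^A$ and $w=Z'^{1/100}$. For $50\le j\le99$, let $\sigma_j$ be the sum of $1/p$ over the primes of $K$ which do not divide $d$ and have prime norm $p\in(w^j,w^{j+1}]$. If $A$ is large, then
$$
\sigma_j\ge\log(1+1/j)-\xi/\log w-o(1)\ge1/200 .
$$
Let $\nu_i$ be the number of ways of choosing one prime divisor of $\gn(x+i)$ from each of these $50$ ranges. As $Z'\le k^{1/200}$, the Chinese remainder theorem shows that $\nu_i$ has mean $\prod\sigma_j+o(1)$ and mean square at most $\prod(\sigma_j+\sigma_j^2)+o(1)$. By the Cauchy--Schwarz inequality, $\nu_i>0$ for at least $\eta k$ indices, where $\eta=\frac12\cdot201^{-50}$. For these indices $q_i(Z')\le q_i(Z)/Z'^{25}$.

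By \eqref{tails}, we have $q_i(Z)\le kZ'$ with at most $(25/A+o(1))k$ exceptions. If $A\ge100/\eta$, at least $\eta k/2\ge\lambda k$ indices have both properties.
\end{proof}

\begin{prop}\label{prop:windows}
In the notation of Lemma \ref{lem:sieve}, put $T=\lfloor Z'^{24}\rfloor$. Let $I$ be a set of at least $(1-\lambda/2)k$ indices. Then there are $\gg\lambda k/T$ pairs of integers $(r,q)$, with $0\le r<k$ and $1\le q\le k$, having the following property. For some ideal $\gq$ of norm $q$, the set
$$
\mathcal T=\{0\le t<T\;:\;r+qt\in I,\ \ \gq_{r+qt}(Z')=\gq\}
$$
has $\gg\lambda^2T$ elements.
\end{prop}

\begin{proof}
At least $\lambda k/2$ indices in $I$ satisfy the conclusion of the lemma. Sort them according to the ideal $\gq=\gq_i(Z')$. Those with a given $\gq$ lie in one class modulo $q=\Norm\gq$. We divide the part of this class in $[0,k)$ into at most $2k/(qT)$ blocks of at most $T$ consecutive terms. Since
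$$
\sum_\gq\frac1{\Norm\gq}\le\prod_{Z'<\Norm\gp\le k}\Big(1-\frac1{\Norm\gp}\Big)^{-1}\ll\frac1\lambda,
$$
there are $O(k/(\lambda T))$ blocks in all. Hence at least half of our indices are assigned to blocks which receive $\gg\lambda^2T$ of them, and there are $\gg\lambda k/T$ such blocks. Finally, a block is determined by $q$ and its first term $r$, because $\gn(x+r)$ has only one divisor of norm $q$.
\end{proof}

\section{Proof of Theorem \ref{thm:forms}}\label{sec:proof}

We may assume that $\ell$ is prime. Suppose that the theorem fails. Then there is a set $I$ of at least $k-k/\sqrt{\log k}$ indices such that
\begin{equation}\label{fail}
\ell\mid\ord_\gp\gn(x+i)\qquad\text{for all }i\in I\text{ and all }\gp\text{ above primes }p>k.
\end{equation}

\subsection{Small exponents}\label{ss:small}

Here we use the following result \cite[Theorem 1.3]{YYZ}.

\begin{thm}[Yu--Yuan--Zhou]\label{thm:YYZ}
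Let $Y$ be a smooth projective curve of genus $g\ge2$ over a number field $K$, whose Jacobian has Mordell--Weil rank $\rho$. Then
$$
\#Y(K)\le10^{13}g^8\Big(1+\frac{3\log g}g\Big)^\rho\le10^{13}g^{8+3\rho/g}.
$$
\end{thm}

We show that \eqref{fail} is impossible if $\ell\le k^\epsilon$, where $\epsilon$ is small in terms of $F$. Implied constants will be independent of $\epsilon$. Put $Z=k^\epsilon$ and $\eta=\epsilon^{1/3}$. Let $\gs_i$ be the part of $\gn(x+i)$ above the primes $p\le Z^A$. For $i\in I_0$, inequality \eqref{erdos} gives $\log\Norm\gs_i\ll\sum\ord_p(i-i_\gp)\log p$, the sum being over the $\gp$ above these primes. Squaring and summing over $i$, we obtain
$$
\sum_{i\in I_0}(\log\Norm\gs_i)^2\ll k\log^2Z+Z^{2A}\log^2k\ll\epsilon^2k\log^2k .
$$
After removing $O(\epsilon^{4/3}k)$ indices from $I$, we may therefore assume that $\Norm\gs_i\le k^\eta$ throughout $I$.

Proposition \ref{prop:windows} now provides at least $k^{1-O(\epsilon)}$ pairs $(r,q)$. The corresponding numbers $x'=(x+r)/q$ are distinct. Indeed, an equality $(x+r)/q=(x+r')/q'$ for two different pairs would give $x=(r'q-rq')/(q'-q)$, contrary to \eqref{big}.

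For each pair choose distinct $t_1,\dots,t_6\in\mathcal T$, and put
$$
f(z)=\frac{(z+t_1)(z+t_2)(z+t_3)}{(z+t_4)(z+t_5)(z+t_6)} .
$$
The factors $q$ and $\gq$, and the denominator of $x$, all cancel from $f(x')$. By \eqref{fail}, the ideal $(f(x'))$ is an $\ell$-th power times $\mathfrak a/\mathfrak b$, where $\mathfrak a$ and $\mathfrak b$ are integral ideals of norm at most $k^{3\eta}$. Given $\mathfrak a$ and $\mathfrak b$, there are $\ell^{O(1)}$ possibilities for the class of $f(x')$ in $K^*/K^{*\ell}$. Each $x'$ therefore lifts to a $K$-rational point on one of $k^{O(\eta)}$ curves
$$
Y\;:\;ay^\ell=f(z)
$$
of genus $g=2\ell-2$. Such a curve has good reduction away from the integer
$$
M=\ell\cdot\Norm(\mathfrak a\mathfrak b)\prod_{i<j}|t_i-t_j|\le k^{O(\eta)}.
$$

We bound the rank $\rho$ of its Jacobian $\mathcal J$ by descent over $L=K(\zeta_\ell)$. The ring $\Z[\zeta_\ell]$ acts on $\mathcal J(L)$; let $\rho'$ be the rank of this module. If $[L:K]=\ell-1$, then $\rho=\rho'$ by Galois descent. Otherwise $\ell$ is bounded, so $\rho\ll\rho'$ in either case. The kernel of $1-\zeta_\ell$ on $\mathcal J$ is generated by differences of ramification points, and is the constant group $(\Z/\ell\Z)^4$. Kummer theory gives
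$$
\rho'\ll[L:\Q]+\#\{\text{primes of $L$ dividing $M$}\}+\dim\mathrm{Cl}(L)[\ell].
$$
Every prime of $L$ has norm at least $\ell$, and Minkowski's bound gives $\log\#\mathrm{Cl}(L)\ll\ell\log\ell$. Hence $\rho\ll\ell\log M/\log\ell$, and Theorem \ref{thm:YYZ} yields $\#Y(K)\le M^{O(1)}$. Counting the numbers $x'$, we find that $k^{1-O(\epsilon)}\le k^{O(\eta)}$. This is false if $\epsilon$ is small enough, and we fix such an $\epsilon$.

\subsection{Large exponents}

Now let $\ell>k^\epsilon$, and return to the original set $I$. Let $(r,q)$ and $\mathcal T$ be as in Proposition \ref{prop:windows}. Fix $t_0\in\mathcal T$ and put $x'=(x+r)/q+t_0$, so that $h(x')=h(x)+O(\log k)$. For $t\in\mathcal T$ we have
$$
x'-(t_0-t)=(x+r+qt)/q .
$$
Since $\gq$ divides $q$, the numerator of this number has no factor above a prime in $(Z',k]$. By \eqref{fail}, it follows that $x'$ satisfies \eqref{H} for the points $b=t_0-t$, provided that $S$ contains all primes above the $p\le Z'$. We use this observation at two scales.

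\medskip\noindent\textbf{The first scale.} Take $Z=\exp((\log k)^{7/10})$, and write $T_1$ for the resulting value of $T$. Choose any $t_0\in\mathcal T$, and let $S$ consist of the primes above the $p\le T_1$. All differences of the points $t_0-t$ are $S$-units, and
$$
m\gg T_1(\log k)^{-3/5},\qquad s\ll T_1(\log k)^{-7/10},\qquad\beta\ll T_1 .
$$
Proposition \ref{prop:height} applies, and gives
\begin{equation}\label{first}
h(x)\le\ell^{\,T_1^3}.
\end{equation}

\medskip\noindent\textbf{The second scale.} Take $Z=\exp((\log k)^{3/4})$. Then $\#\mathcal T=\delta T$ with $\delta\gg(\log k)^{-1/2}$. We need many differences $t-t_0$ with a small least common multiple.

Put $y=(\log k)^{9/10}$ and $u=\lfloor20\log Z'/\log y\rfloor$. Let $\mathcal B$ be the set of products of $u$ distinct primes not exceeding $y$. Its elements are at most $Z'^{20}$. Since $\pi(y)/u\gg y^{1/6}$, we have
$$
\#\mathcal B\ge(\pi(y)/u)^u\ge Z'^3 .
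$$
Let $B=\lceil4/\delta\rceil$ and $b\in\mathcal B$. The sets $\mathcal T+jb$, for $0\le j<B$, lie in $[0,2T)$. By the Cauchy--Schwarz inequality,
$$
\sum_{0\le j,j'<B}\#\big((\mathcal T+jb)\cap(\mathcal T+j'b)\big)\ge\frac{(B\cdot\#\mathcal T)^2}{2T}\ge2B\cdot\#\mathcal T .
$$
The diagonal terms contribute $B\cdot\#\mathcal T$. Hence there are at least $\#\mathcal T/2$ pairs $(t,j)$, with $1\le j<B$, for which both $t$ and $t+jb$ belong to $\mathcal T$. Summing over $b$, we find $t_0\in\mathcal T$ and $1\le j<B$ such that $t_0+jb\in\mathcal T$ for at least $\#\mathcal B/(2B)\ge Z'^2$ values of $b$.

Let $b_1,\dots,b_m$ be the corresponding numbers $-jb$, and let $S$ consist of the primes above the $p\le Z'$. The $b_i$ are $S$-units, and
$$
m\ge Z'^2,\qquad s\ll Z',\qquad\beta\ll\log B+y=o(\log\ell).
$$
Thus Proposition \ref{prop:gap} applies to $x'$. As $T_1^3=o(m)$, its second alternative is excluded by \eqref{first}. We conclude that
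$$
h(x+i)\le\ell^{1/2}+O(\log k)\qquad(0\le i<k).
$$

If $i\in I$ and a prime above some $p>k$ divided $\gn(x+i)$, then \eqref{fail} would give $h(x+i)\gg\ell\log k$. So there is no such prime. But then \eqref{fail} also holds with $\ell=2$, which was shown to be impossible in Section \ref{ss:small}. This completes the proof of Theorem \ref{thm:forms}.

\section{Concluding Remarks}

The argument of Section \ref{ss:small} does not use the reality of the roots. Theorem \ref{thm:forms} therefore holds for every irreducible form of degree at least two, provided that $\ell$ has a prime factor not exceeding $k^\epsilon$. For larger exponents, the essential use of total reality is in Lemma \ref{lem:coh}. Over a general number field one would want a bound for the $\ell$-rank of $K_{2n-2}(\cO_K)$ which is exponential in $n$ and independent of $\ell$. The known estimates are much weaker.

Theorem \ref{thm:fields} gives finiteness, and not the full analogue of Erd\H{o}s's conjecture over $K$. For an arbitrary $x\in K$, a prime of residue degree greater than one above $p$ may divide one term in every $p$. We cannot rule out that this happens for many $p\le k$, and then the averaging in Lemma \ref{lem:sieve} breaks down. For $x=n/d+\alpha$ with $\alpha$ fixed, only boundedly many such primes occur.

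Finally, the method needs many more branch points than bad primes. In its present form it says nothing about forms of small degree, and in particular nothing about the equation $ax^\ell+by^\ell=cz^\ell$.

\begin{thebibliography}{99}

\bibitem{Al} N. Alon, \emph{Problems and results in extremal combinatorics I}, Discrete Math. 273 (2003), 31--53.

\bibitem{Be} S. Beckmann, \emph{On extensions of number fields obtained by specializing branched coverings}, J. Reine Angew. Math. 419 (1991), 27--53.

\bibitem{BS} M. A. Bennett and S. Siksek, \emph{A conjecture of Erd\H{o}s, supersingular primes and short character sums}, Ann. of Math. 191 (2020), 355--392.

\bibitem{Bo} J.-B. Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 241--312.

\bibitem{CT} A. Chambert-Loir and A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009), 977--1014.

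\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's Last Theorem}, J. Reine Angew. Math. 490 (1997), 81--100.

\bibitem{DP} P. Das and K. Pratt, \emph{Improved exponent bounds for Erd\H{o}s--Selfridge curves}, arXiv:2609.38076.

\bibitem{DR} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980), 227--286.

\bibitem{ES} P. Erd\H{o}s and J. L. Selfridge, \emph{The product of consecutive integers is never a power}, Illinois J. Math. 19 (1975), 292--301.

\bibitem{Er} M. Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra Comput. 22 (2012), 1230001.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. 677 (2013), 71--134.

\bibitem{FKV} G. Frey, E. Kani and H. V\"olklein, \emph{Curves with infinite $K$-rational geometric fundamental group}, in Aspects of Galois Theory, Cambridge Univ. Press, 1999, 85--118.

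\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{HM} R. Hain and M. Matsumoto, \emph{Weighted completion of Galois groups and Galois actions on the fundamental group of $\PP^1-\{0,1,\infty\}$}, Compositio Math. 139 (2003), 119--167.

\bibitem{KP} T. Keller and C. Pagano, \emph{Golod--Shafarevich for arithmetic surfaces}, arXiv:2610.06461.

\bibitem{Pr} K. Pratt, \emph{Perfect powers with small exponents from products of terms in progression}, arXiv:2611.33008.

\bibitem{ST} A. Schinzel and R. Tijdeman, \emph{On the equation $y^m=P(x)$}, Acta Arith. 31 (1976), 199--204.

\bibitem{So} C. Soul\'e, \emph{On higher $p$-adic regulators}, in Algebraic $K$-theory (Evanston 1980), Lecture Notes in Math. 854, Springer, 1981, 372--401.

\bibitem{Wi} A. Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann. of Math. 131 (1990), 493--540.

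\bibitem{Wt} E. Witt, \emph{Die Unterringe der freien Lieschen Ringe}, Math. Z. 64 (1956), 195--216.

\bibitem{Xu} S. Xu, \emph{A conjecture of Erd\H{o}s on products of terms in arithmetic progression}, arXiv:2612.26206.

\bibitem{YYZ} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017), 1123--1171.

\end{thebibliography}

\end{document}
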